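\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\LL}{\mathfrak{L}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ord}{\operatorname{ord}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Local character expansions]{Computations of local character expansions from conductors and root numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
For a quasi-split symplectic, orthogonal or unitary group over any $p$-adic field, we compute from the parameter the germ at the identity of the stable character of every tempered $L$-packet and every Arthur packet. After parabolic induction is inverted, the germ is an integral combination of the germs of a fixed family of twisted degenerate principal series. The integers come from a product formula whose exponents are read off from Artin conductors and root numbers of tensor products. Nothing is assumed about $p$ or about ramification. The proof compares the restrictions of unitary representations of $GL_N$ to two opposite maximal parabolic subgroups.
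\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $F$ be a finite extension of $\mathbb{Q}_p$, with $p$ arbitrary, and let $\varpi$ be a uniformizer of $F$. Let $E$ be $F$ or a quadratic extension of $F$, with ring of integers $\fo$ and residue field of order $q$. A bar denotes the generator of $\mathrm{Gal}(E/F)$. We put $G_N=GL_N(E)$, $g^*={}^t\bar g$ and $\theta(g)=Jg^{*-1}J^{-1}$, where $J$ is antidiagonal with alternating entries $\pm1$. We fix a non-trivial character $\psi$ of $E$ that factors through the trace to $F$.

By Howe \cite{Ho} and Harish-Chandra \cite{HC}, the character of an irreducible representation $\pi$ of a reductive group over $F$ satisfies
\[
\Theta_\pi(\exp Y)=\sum_{\CO}c_{\CO}(\pi)\hat\mu_{\CO}(Y)
\]
for small $Y$, where $\CO$ runs over the nilpotent orbits. For very supercuspidal $\pi$ the coefficients are multiples of Shalika germs, and Tsai \cite{Ts} gave an algorithm for them in terms of point counts on covers of Hessenberg varieties. Spice \cite{Sp} obtained asymptotic expansions for tame supercuspidal characters. For $GL_n$ there are explicit results for tame Shalika germs \cite{KT}, for the principal blocks \cite{Gu} and for unipotent representations \cite{CK}. These results do not cover wildly ramified supercuspidal representations.

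One would like to read the coefficients from the Langlands parameter. For classical groups, the results known to us in this direction concern the two ends of the expansion. The constant term for a discrete series is a multiple of the formal degree, which is governed by the adjoint $\gamma$-factor \cite{HII,BP}. The leading orbits are studied in \cite{JLZ,AC}. In the opposite direction, Waldspurger \cite{Wa} expresses root numbers as integrals of twisted characters.

This article treats the whole expansion. An Arthur parameter of a classical group is a sequence $\phi=(\phi_1,\phi_2,\dots)$ of conjugate self-dual tempered parameters, where $\phi_a$ is the multiplicity space of the $a$-dimensional representation of Arthur's $SL_2$. Its stable character is equivalent to the twisted character of a representation $\Pi_\phi$ of $G_N$. Let $\Theta[\phi]$ be the germ of this twisted character above the identity.

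We compare $\phi_a$ with a sum of characters $\phi^\circ_a$ having the same dimension and determinant. For irreducible $\delta$, the conductor and root number of $(\phi_a-\phi_a^\circ)\otimes\delta^\vee$ give an integer $n_{a,\delta}$. Let $y_{a,\delta}$ remove two copies of $\delta$ from $\phi_a$ and add one copy to each of $\phi_{a-1}$ and $\phi_{a+1}$; if $\delta\ne\delta^\theta$, do the same for $\delta^\theta$. Our main result is
\begin{equation}\label{intro}
\Theta[\phi]=\pm\,\Theta\Big([\phi^\circ]\prod_{a,\ \delta=\delta^\theta}(1-y_{a,\delta})^{\lceil n_{a,\delta}/2\rceil}(1+y_{a,\delta})^{\lfloor n_{a,\delta}/2\rfloor}\prod_{a,\ \delta\neq\delta^\theta}(1-y_{a,\delta})^{n_{a,\delta}}\Big).
\end{equation}
The sign is an explicit product of root numbers, and the last product is over suitable representatives; Theorem \ref{main} is the precise statement. Iteration of (\ref{intro}) gives
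\[
\Theta[\phi]=\sum_\iota m(\phi,\iota)\,R_\iota,\qquad m(\phi,\iota)\in\Z .
\]
Up to parabolic induction and its inverse, $R_\iota$ is the twisted germ of a representation induced from characters in a fixed finite set. Only finitely many terms are needed. Through endoscopy we obtain a formula for every coefficient $c_\CO(\pi)$ of every tempered representation of a quasi-split classical group (Corollary \ref{classical}).

The germs $R_\iota$ depend only on $E/F$. They play the part that the degenerate principal series play in Howe's form of the expansion for $GL_n$. We do not expand them further in terms of the $\hat\mu_\CO$. What we determine completely is the dependence on the representation.

The proof has two parts. Tadi\'c's identity for Speh representations \cite{Ta} produces the factors $1\pm y$. That identity has the form of the $Q$-system of Kirillov and Reshetikhin, and solving such systems by power series is an idea taken from \cite{KNT}. The main part is a converse theorem for germs (Theorem \ref{related}): if two parameters have the same conductors and root numbers for all twists of dimension at most $k$, their germs agree to an order that grows with $k$. To prove it, we show that the restriction of $\Pi_\phi$ to the parabolic subgroup of type $(N-j,j)$ sees only the dimension and determinant of $\phi_j$. The discrepancy between this parabolic and its opposite is a $\gamma$-factor, as in the construction of Gelfand and Kazhdan \cite{GK} for generic representations and $j=1$. On the vectors that detect the germ, this $\gamma$-factor involves only twists of small dimension.

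Section 2 introduces the exponents, the module of germs and the test vectors. Section 3 compares the two restrictions and computes the sign. In Section 4 we prove the converse theorem and the formula, and then pass to classical groups.

\section{Twisted germs}

\subsection{Parameters and local constants}\label{param}

We identify irreducible tempered representations of the groups $G_n$ with bounded representations of $W_E\times SL_2(\mathbb{C})$, so that sums correspond to parabolic induction $\times$. A \emph{parameter} is a virtual representation of this kind. We have $X^\theta=\bar X^\vee$. We write $\fa(X)$ for the Artin conductor, and $\eps(X)$, $\gamma(X)$ for the local factors at $1/2$ with respect to $\psi$. Then
\begin{equation}\label{dual}
\eps(X)\eps(X^\vee)=\eps(X)\eps(X^\theta)=(\det X)(-1).
\end{equation}
The unitary unramified twists of an irreducible $\delta=\rho\otimes S_m$ form a \emph{circle}. Let $t(\delta)$ be the number of unramified characters that fix $\delta$.

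Call $\Delta$ \emph{balanced} if $\dim\Delta=0$ and $\det\Delta=1$. In that case
\begin{equation}\label{wind}
\eps(\Delta\otimes\delta^\vee|\cdot|^z)=q^{-z\,\fa(\Delta\otimes\delta^\vee)}\eps(\Delta\otimes\delta^\vee).
\end{equation}
By Deligne and Henniart \cite[Th\'eor\`eme 4.6]{DH}, $\gamma(\Delta\otimes\delta^\vee)=\eps(\Delta\otimes\delta^\vee)=1$ once the slope of $\delta$ is large. So in each dimension this holds outside finitely many circles. We refer to this as \emph{stability}. If $\Delta$ is balanced and both $\Delta$ and $X$ are $\theta$-stable, then (\ref{dual}) gives $\eps(\Delta\otimes X^\vee)=\eps(X\otimes\Delta^\vee)=\pm1$. This sign is $1$ if $X$ is \emph{hyperbolic}, meaning $X=\tau+\tau^\theta$.

\begin{definition}
Two $\theta$-stable parameters are {\bf $k$-related} if their difference $\Delta$ is balanced, $\fa(\Delta\otimes\delta^\vee)=0$ for all irreducible $\delta$ of dimension at most $k$, and $\eps(\Delta\otimes\delta^\vee)=1$ for those of them that are $\theta$-stable.
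\end{definition}

Put $\delta^\pm=\rho\otimes S_{m\pm1}$ and $\beta_\delta=\delta^++\delta^--2\delta$, which is balanced. For a representation $X$ of $W_E$ one has $\eps(X\otimes S_m)=\eps(X)^m\det(-\mathrm{Frob}\,|\,X^{I})^{m-1}$, where $I$ is the inertia group. Since $S_m\otimes S_n$ has $\min(m,n)$ summands, we get
\begin{equation}\label{beta}
\eps(\beta_\delta\otimes\delta^\vee|\cdot|^z)=-q^{-t(\delta)z},\qquad \eps(\beta_\delta\otimes\delta'^\vee)=1\ \text{ for $\delta'$ off the circle of $\delta$.}
\end{equation}

On a $\theta$-stable circle, $\theta$ is a reflection and has two fixed points. Let $\CD_0$ be the set of $\theta$-stable irreducible parameters. Let $\CD_1$ contain one point from each pair of circles exchanged by $\theta$. For $\delta\in\CD_0$ put $\delta^\natural=\delta$ and $\beta^\natural_\delta=\beta_\delta$. For $\delta\in\CD_1$ put $\delta^\natural=\delta+\delta^\theta$ and $\beta_\delta^\natural=\beta_\delta+\beta_{\delta^\theta}$.

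A \emph{system of exponents} for a balanced $\theta$-stable $\Delta$ is a family of integers $n_\delta$ such that
\begin{equation}\label{expo}
\begin{aligned}
&n_\delta=\fa(\Delta\otimes\delta^\vee)/t(\delta)&&(\delta\in\CD_1),\\
&n_\delta+n_{\delta'}=\fa(\Delta\otimes\delta^\vee)/t(\delta),\quad(-1)^{n_\delta}=\eps(\Delta\otimes\delta^\vee)&&(\delta\in\CD_0),
\end{aligned}
\end{equation}
where $\delta'$ is the other fixed point on the circle of $\delta$. We also require that in each dimension almost all $n_\delta$ vanish. Such a system exists by (\ref{wind}) and stability. By (\ref{beta}),
\begin{equation}\label{approx}
\Delta\ \text{ is $k$-related to }\sum_{\dim\delta\le k}n_\delta\,\beta_\delta^\natural\quad\text{for every }k.
\end{equation}

Let $\CP$ be the group of finitely supported sequences $\phi=(\phi_a)_{a\ge1}$ of $\theta$-stable parameters. We write $X[a]$ for the sequence with $X$ in place $a$, and $X[0]=0$. Put
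\[
\lambda(\phi)_i=\sum_{a\ge i}\dim\phi_a,\qquad h(\phi)=\sum_a\binom a2\dim\phi_a,\qquad \nu(\phi)=\prod_{\substack{a<b\\ a+b\ \mathrm{odd}}}\eps(\phi_a\otimes\phi_b^\vee)^a .
\]
For balanced $\theta$-stable $\Delta$ we have
\begin{equation}\label{nu}
\nu(\phi+\Delta[j])/\nu(\phi)=\prod_b\eps(\Delta\otimes\phi_b^\vee)^{(j+b)\min(j,b)}=\pm1 .
\end{equation}
For tempered $\pi$, let $u(\pi,a)$ be the Langlands quotient of $\pi|\cdot|^{(a-1)/2}\times\dots\times\pi|\cdot|^{(1-a)/2}$. For effective $\phi$, the representation $\Pi_\phi=\times_a\,u(\phi_a,a)$ is irreducible and unitary \cite{Be}.

\subsection{Homogeneity and induction}

We extend each $\theta$-stable irreducible $\Pi$ to $G_N\rtimes\langle\theta\rangle$ by the \emph{Whittaker normalization}: $\theta$ fixes the $\psi$-Whittaker functional of the standard module of $\Pi$. For any $\tau$, this induces an action of $\theta$ on $\tau\times\Pi\times\tau^\theta$.

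\begin{lemma}\label{whit}
Let $\tau$ be irreducible. Then $\theta$ acts with the Whittaker normalization on the constituent of $\tau\times\Pi\times\tau^\theta$ whose Langlands parameter is the sum of the three parameters.
\end{lemma}

\begin{proof}
Replace $\tau$ and $\Pi$ by their standard modules. We get $\delta_1\times\dots\times\delta_m\times\Pi_t\times\delta_m^\theta\times\dots\times\delta_1^\theta$, with $\delta_i$ essentially discrete and $\Pi_t$ tempered, and the constituent occurs once in it. The induced action fixes the Jacquet integral. When the $\delta_i$ are unitary the representation is irreducible, so its twisted character is unchanged if we permute the $\delta_i$ or replace $\delta_i$ by $\delta_i^\theta$. By analytic continuation this holds in general. We may therefore assume that the representation is standard, and then the claim is the definition.
\end{proof}

Let $s\in G_N\theta$ be an involution. Its centralizer $G_s$ is a unitary group if $E\ne F$. If $E=F$, it is $Sp_N$ for even $N$ and an orthogonal group for odd $N$. By Clozel \cite{Cl}, the twisted character of $\Pi$ at $\exp(Y)s$ equals $\sum c_\CO\hat\mu_\CO(Y)$ for small regular semisimple $Y\in\mathrm{Lie}\,G_s$. Here $\CO$ runs over the nilpotent orbits of $G_s$. The \emph{twisted germ} of $\Pi$ is this function of $(s,Y)$, multiplied by the square root of the absolute value of the Weyl discriminant.

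A function $f$ has \emph{degree} $d$ if $f(s,t^2Y)=|t|_F^{2d}f(s,Y)$. The term of $\CO$ has degree $d(\CO)=\frac12(\dim G_s-\dim\CO-\operatorname{rank}G_s)$. Let $\CG_N$ be the span of the $G_N$-invariant homogeneous functions of $(s,Y)$, and let $\CG=\bigoplus_N\CG_N$.

The twisted van Dijk formula \cite{HL} computes the germ of $\tau\times\Pi\times\tau^\theta$, for $\tau$ a representation of $G_a$. It is a sum over the $Y$-stable isotropic subspaces $W$ of dimension $a$. The term of $W$ is the product of the normalized germ of $\tau$ on $W$ and the twisted germ of $\Pi$ on $W^\perp/W$. Taking for $\tau$ the trivial representation $1_a$, we get commuting operators $e_a$ on $\CG$. The degree of $e_a$ is $2\alpha\binom a2$, where $\alpha=[E:F]/2$.

Near $1$, the character of any $\tau$ is an integral combination of characters of products $1_{a_1}\times\dots\times1_{a_m}$ \cite{Ho}. So $\tau$ acts on $\CG$ by a polynomial $Z(\tau)$ in the $e_a$. For $\Pi_\phi$, whether or not it is $\theta$-stable, the following holds \cite[II.2]{MW}:
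\begin{equation}\label{howe}
\parbox{0.82\textwidth}{the transpose of $(a_1,\dots,a_m)$ is always $\le\lambda(\phi)$ in the dominance order, and the term with equality has coefficient $1$.}
\end{equation}
In particular $Z(u(\tau,a))$ is $e_a^{\dim\tau}$ plus terms of higher degree.

\begin{lemma}
Each $e_a$ is injective on $\CG$.
\end{lemma}

\begin{proof}
A pair $(s,Y)$ is the orthogonal sum of an elliptic pair and of hyperbolic pairs attached to elliptic elements $Y_i\in\mathfrak{gl}_{m_i}(E)$. Given $f\neq0$, choose a point with $f\ne0$ and with as few hyperbolic summands as possible. Suppose $b$ of them have $m_i=a$. Let these vary, fix the rest, and divide by the discriminant factors of the varying $Y_i$. This gives a non-zero symmetric function $f_0$ of $b$ variables.

If $e_af=0$, minimality gives $\sum_if_0(Y_0,\dots,\hat Y_i,\dots,Y_b)=0$ whenever the total element is regular. Complete the given $b$ elements to $2b+1$ elements in general position. The inclusion matrix between the $b$-subsets and the $(b+1)$-subsets of a $(2b+1)$-set is invertible \cite{Go}. Hence $f_0$ vanishes at the given point, a contradiction.
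\end{proof}

So $\CG$ embeds in the space $\hat\CG$ of series $\sum_{d\ge d_0}f_d$, where $f_d\in\CG[e_1^{-1},e_2^{-1},\dots]$ has degree $d$. Let $\ord$ denote the least degree that occurs. Each $Z(u(\tau,a))$ is invertible on $\hat\CG$.

For effective $\phi\in\CP$, let $\Theta[\phi]$ be the twisted germ of $\Pi_\phi$. By Lemma \ref{whit},
\begin{equation}\label{hyp}
\Theta[\phi+(\tau+\tau^\theta)[a]]=Z(u(\tau,a))\,\Theta[\phi].
\end{equation}
Every $\phi\in\CP$ becomes effective after adding hyperbolic terms. Thus (\ref{hyp}) defines $\Theta[\phi]\in\hat\CG$ for all $\phi\in\CP$. Note that the operation (\ref{hyp}) raises $\ord$ and $\alpha h$ by the same amount.

\subsection{Test vectors}

We use a variant of the characters of Howe \cite{Ho} and M\oe glin--Waldspurger \cite{MW}; see \cite{Ko} for the twisted setting. A \emph{test datum of type $\lambda$} consists of an element $s\in G_N\theta$, a nilpotent $f\in\mathfrak{gl}_N(E)$ of Jordan type $\lambda$, an $s$-stable lattice $\LL$ in the $F$-vector space $\mathfrak{gl}_N(E)$, and scalars $t_l\in E^\times$ with $|t_l\varpi^{2l}|\to\infty$. We require that for large even $l$,
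\[
\chi_l(1+X)=\psi(t_l\tr fX)
\]
is an $s$-invariant character of $K_l=1+\varpi^{2l}\LL$. Then $s$ acts on the $\chi_l$-eigenspace $\CE_l(\Pi)$. Two kinds of data are needed.

\begin{itemize}
\item[(I)] $s$ is an involution, $f\in\mathrm{Lie}\,G_s$, $t_l=\varpi^{-3l}$, and $\LL=\LL^+\oplus\LL^-$ is adapted to the eigenspaces of $s$.
\item[(II)] $f$ is a Jordan matrix, $\LL=M_N(\fo)$, and $t_l=t_0\varpi^{-4l}$, where $\psi(t_0\,\cdot)$ has conductor $\fo$. The element $s\in GL_N(\fo)\theta$ fixes $t_0f$; a suitable monomial matrix times $\theta$ does so.
\end{itemize}

\begin{lemma}\label{test}
(1) Let $\Lambda$ be an upward closed set of partitions of $N$. Suppose a linear combination of representations has $\tr(s\,|\,\CE_l)=0$ for large $l$, for all data (I) with type in $\Lambda$. Then $c_\CO=0$ for all $\CO$ with type in $\Lambda$.

(2) For a datum (II) of type $\lambda$ and large $l$, the space $\CE_l(\Pi_\phi)$ is a line if $\lambda(\phi)=\lambda$, and is zero if $\lambda(\phi)<\lambda$.
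\end{lemma}

\begin{proof}
(1) For $(X,Y)\in\frac12\varpi^{2l}\LL^-\times\varpi^{2l}\LL^+$ put $g=\exp X\exp Y\exp X$. Then $g\equiv1+2X+Y$ modulo $\varpi^{4l-C}\LL$ for a constant $C$. For large $l$ this is a bijection onto $K_l$ which preserves normalized measures, and $\chi_l(g)=\psi(t_l\tr fY)$. Also $gs$ is conjugate to $\exp(Y)s$. Hence
\[
\tr(s\,|\,\CE_l)=\sum_\CO c_\CO\,\mu_\CO\big(\varpi^{-3l}(f+\varpi^{l}\LL')\big),
\]
where $\LL'$ is dual to $\LL^+$. If the claim fails, take $f$ in a maximal orbit with $c_\CO\ne0$ and type in $\Lambda$. For large $l$ that orbit gives the only non-zero term.

(2) The dimension of $\CE_l(1_{a_1}\times\dots\times1_{a_m})$ is the number of flags of type $(a_i)$ over $\fo/\varpi^{2l}$ that are strictly lowered by $f$. There is none if the transpose of $(a_i)$ is $<\lambda$. If it equals $\lambda$ and the $a_i$ decrease, the only one is $(\ker f^i)$. Now use (\ref{howe}).
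\end{proof}

\begin{lemma}\label{degree}
Let $\phi$ be effective, with $\phi_a=0$ for $a>r$. If an orbit $\CO$ of type $\lambda$ occurs in $\Theta[\phi]$, then the numbers $k_j=\sum_{i\le j}(\lambda(\phi)_i-\lambda_i)$ are non-negative, and
\[
d(\CO)\ge\alpha h(\phi)+\tfrac14\Big(\sum_jk_j-r\Big).
\]
\end{lemma}

\begin{proof}
By (\ref{howe}) and the untwisted expansion, $\CE_l(\Pi_\phi)=0$ for large $l$ unless the type is $\le\lambda(\phi)$. So $k_j\ge0$ by Lemma \ref{test}(1). The usual formulas for dimensions of centralizers give $d(\CO)\ge\alpha\sum(i-1)\lambda_i-\ell/4$, where $\ell$ is the number of parts of $\lambda$. We have $\sum(i-1)\lambda_i=h(\phi)+\sum k_j$. Finally $\ell\le r+\sum k_j$, because $k_j\ge1$ for $r\le j<\ell$.
\end{proof}

Together with (\ref{hyp}), this shows that for every $\phi\in\CP$ supported in $a\le r$,
\begin{equation}\label{order}
\ord\Theta[\phi]\ge\alpha h(\phi)-r/4 .
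\end{equation}

\section{A comparison of restrictions}

\subsection{The mirabolic subgroup}

In this section representations act on Hilbert spaces, and $\Pi^\infty$ denotes the smooth vectors. We say that $\Pi_\phi$ has \emph{Arthur type} whenever $\phi$ is effective, even if the $\phi_a$ are not $\theta$-stable. We view $\tau\times\Pi_0$ as the space of square integrable sections over the Grassmannian of subspaces $W\subset E^N$, with fiber $\tau(W)\otimes\Pi_0(E^N/W)$. Null sets are ignored.

Let $v_i$ be the standard basis of $E^N$ and $\xi_i$ the dual basis. Let $P$ and $\bar P$ be the stabilizers of $\xi_N$ and $v_N$, and let $H=P\cap\bar P=G_{N-1}$. For $\Pi=\Pi_\phi$ put $d=\lambda(\phi)_1$, $\Pi^{[j]}=\times_a\,u(\phi_{a+j},a)$ and $\Pi^-=\Pi^{[1]}$. The shifted highest derivative of $\Pi$ is $\Pi^-$. We use the following results of Bernstein and Zelevinsky \cite{BZ,Be}.

\begin{itemize}
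\item[(B1)] $\Pi|_P$ is irreducible. It is the space of sections over the subspaces $W\subset\ker\xi_N$ of dimension $N-d$, with fiber $\Pi^-(W)\otimes\eta(E^N/W)$. Here $\eta$ is the common restriction of all tempered representations of $G_d$ to the mirabolic subgroup.
\item[(B2)] The $H$-module $\Pi^\infty$ has a filtration with layers $\Pi^{\langle i\rangle}\times\mathrm{GG}_{i-1}$, $1\le i\le d$. Here $\Pi^{\langle i\rangle}$ is the shifted derivative and $\mathrm{GG}_{i-1}$ is the Gelfand--Graev representation of $G_{i-1}$. The layer $i=d$ is a submodule $\Pi_c$, whose natural completion is the model in (B1). For $i<d$, no constituent of $\Pi^{\langle i\rangle}$ has a unitary central character.
\end{itemize}

The Whittaker--Plancherel formula (see \cite{BP}) gives the multiplicity free decomposition
\begin{equation}\label{planch}
\Pi|_H=\int^\oplus\Pi^-\times\sigma\;d\sigma
\end{equation}
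over the tempered dual of $G_{d-1}$, with Plancherel measure. By iteration, $\Pi|_{G_{N-j}}$ is an integral of non-zero multiples of the representations $\Pi^{[j]}\times\sigma$, with $\sigma$ tempered.

\subsection{Two opposite parabolic subgroups}\label{two}

Fix $\theta$-stable tempered representations $\pi,\pi'$ of $G_n$, $n\geq 1$, with the same central character. Let $Q_j$ be the stabilizer of $\Xi_0=\langle\xi_{N-j+1},\dots,\xi_N\rangle$, and let $\bar Q_j$ be the stabilizer of $V_0=\langle v_{N-j+1},\dots,v_N\rangle$. A $Q_j$-equivariant operator $A$ between two representations of $G_N$ has a translate $A_\Xi=gAg^{-1}$ for each $\Xi=g\Xi_0$. Likewise a $\bar Q_j$-equivariant operator $B$ has translates $B_V$.

We first construct a unitary $Q_j$-equivariant operator $A:u(\pi,j)\to u(\pi',j)$. For $j=1$ it is the identification of Kirillov models. For $j\ge2$, use the model (B1). On the fiber at $W$, apply the operator $A_{\Xi_0|_W}:u(\pi,j-1)\to u(\pi',j-1)$. The resulting operator $A$ is equivariant for $P\cap Q_j$.

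\begin{lemma}
This operator is $Q_j$-equivariant.
\end{lemma}

\begin{proof}
Let $D\subset P\cap Q_j$ be the pointwise stabilizer of $\Xi_0$. By Lapid and Mao \cite{LM}, the Kirillov--Shalika model of $u(\pi,j)$ contains the compactly supported functions, and its $L^2$ inner product is the invariant one. That is, $u(\pi,j)|_D$ is unitarily induced from a character of the unipotent radical of type $(j,\dots,j)$, namely $\psi$ of the sum of the traces of the superdiagonal blocks. This representation of $D$ is irreducible, by Mackey's theorem and induction on $n$.

Since $D$ is normal in $Q_j$, the operator $A$ is equivariant up to a character of $Q_j/D=G_j$. That character is trivial on $P\cap Q_j$. As $j\ge2$, it is trivial.
\end{proof}

Now let $\Pi_0$ have Arthur type, and put $\Pi=u(\pi,j)\times\Pi_0$ and $\Pi'=u(\pi',j)\times\Pi_0$. Applying $A_{\Xi_0|_W}$ on the fiber at $W$ gives a unitary $Q_j$-equivariant operator $A:\Pi\to\Pi'$. Let $A^\theta$ be the same operator for $\Pi_0^\theta$. Choose unitary operators $T:\Pi\to u(\pi,j)\times\Pi_0^\theta$ and $T':\Pi'\to u(\pi',j)\times\Pi_0^\theta$ that carry the action of $g$ to that of $g^{*-1}$. Then
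\[
B=T'^{-1}A^\theta T
\]
is $\bar Q_j$-equivariant. Let $\Gamma$ be the unitary operator on $\Pi$ that acts by $\gamma((\pi-\pi')\otimes\sigma^\vee)$ on the part of $\Pi|_{G_{N-j}}$ of type $\Pi^{[j]}\times\sigma$.

\begin{theorem}\label{compare}
We have $B=\kappa A\Gamma$ for a constant $\kappa$.
\end{theorem}

\begin{proof}
Suppose first that $j=1$ and $\Pi_0$ is tempered. Up to scalars, $A$ and $A^\theta$ identify Kirillov models. The components of a Whittaker function in (\ref{planch}) are its Rankin--Selberg integrals at $1/2$. By the functional equation \cite{JPSS}, $T$ maps the $\sigma$-component to the $\sigma^\theta$-component by $\gamma(\Pi\otimes\sigma^\vee)$ times an operator that depends on $\Pi$ only through its central character, up to a global scalar. The claim follows.

Next let $j=1$ with $\Pi_0$ arbitrary. Let $d_0$ be the integer $d$ of $\Pi_0$, and let $\tau_0$ be any tempered representation of $G_{d_0}$. Almost every $W$ misses $v_N$. Apply (B1), transported by $g\mapsto g^{*-1}$, to $\Pi_0(E^N/W)$ and the image of $v_N$. By induction in stages, $\Pi|_{\bar P}$ is the space of sections over the subspaces $\tilde W\ni v_N$ of dimension $n+d_0$, with fiber
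\[
(\pi\times\tau_0)(\tilde W)\otimes\Pi_0^-(E^N/\tilde W).
\]
The group $H$ is transitive on these $\tilde W$. The operators $A$ and $\Gamma$ act fiberwise, by the corresponding operators for $\pi\times\tau_0$. By the first case, $A\Gamma$ commutes on a fiber with the stabilizer of that fiber in $\bar P$. Hence $A\Gamma$ is $\bar P$-equivariant. So is $B$, and $\Pi|_{\bar P}$ is irreducible.

Finally let $j\ge2$. By (B1) for $u(\pi,j)$ and induction in stages, $\Pi|_P$ is the space of sections over the $W\subset\ker\xi_N$ of dimension $n(j-1)$, with fiber
\[
u(\pi,j-1)(W)\otimes(\pi\times\Pi_0)(E^N/W).
\]
Only the mirabolic subgroup acts on the second factor, so this factor is the same for $\pi$ and $\pi'$. By construction, $A$ acts by $A_{\Xi_0|_W}$ on the first factor. Decomposing the second factor by (\ref{planch}), we find
\begin{equation}\label{fiber}
A=\int^\oplus A(\sigma)\,d\sigma,
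\end{equation}
where $A(\sigma)$ is the operator $A$ for the data $j-1$ and $\Pi_0^-\times\sigma$.

The same holds for $A^\theta$ and $\Gamma$, and $T,T'$ carry $\sigma$-components to $\sigma^\theta$-components. By induction on $j$, the operator $A^{-1}B\Gamma^{-1}$ is a scalar on each component. So it commutes with $H$. It also commutes with $Q_j\cap\bar Q_j=G_{N-j}\times G_j$, because $A^{-1}B$ and $\Gamma$ do. These two groups generate $G_N$, and Schur's lemma applies.
\end{proof}

\subsection{The sign}

Suppose now that $\Pi=\Pi_\phi$ and $\Pi'=\Pi_{\phi'}$ are $\theta$-stable. From here on, the operator $T$ of a $\theta$-stable representation is the action of $J^{-1}\theta$. The operators $T^2$ and $T'^2$ are the same sign, so $B=T'^{-1}AT=T'AT^{-1}$.

\begin{theorem}\label{sign}
We have $\kappa=\nu(\phi')/\nu(\phi)$.
\end{theorem}

\begin{proof}
The root numbers enter through the following lemma.

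\begin{lemma}\label{ggp}
Let $\Pi_1,\Pi_2$ be $\theta$-stable irreducible unitary representations of $G_N$ and $H$, with operators $T_1,T_2$. Every $H$-map $L:\Pi_1^\infty\to\Pi_2^\infty$ satisfies $LT_1=c\,\eps(\Pi_1\times\Pi_2^\vee)\,T_2L$. The sign $c$ depends only on $N$ and on the central characters.
\end{lemma}

\begin{proof}
The representation $\Pi_2^\vee$ is the complex conjugate of $\Pi_2$. So the dual action of $\theta$ has the Whittaker normalization for $\psi^{-1}$. Pull $L$ back to an $H$-invariant form on the product of the standard modules of $\Pi_1$ and $\Pi_2^\vee$. By Chan \cite[Theorem 1.1]{Ch}, the space of invariant forms on a product of standard modules of $G_N$ and $G_{N-1}$ is a line. It is spanned by the value at $1/2$ of the Rankin--Selberg integral divided by the $L$-factor \cite{JPSS}. By $\theta$-stability, the two $L$-factors in the functional equation are the same function. The functional equation at $1/2$ is then the assertion.
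\end{proof}

Choose a unitary supercuspidal $\rho$ of dimension $\lfloor(d-1)/2\rfloor$ such that no unramified twist of $\rho$ lies in the cuspidal support of $\Pi$ or $\Pi'$. Put $\sigma_0=\rho\times\rho^\theta$ if $d$ is odd, and $\sigma_0=\rho\times1\times\rho^\theta$ if $d$ is even. If $d\le2$, omit $\rho$.

The point $\Pi^-\times\sigma_0$ of the Bernstein variety of $H$ is not in the support of any layer with $i<d$ in (B2). Indeed, $\rho$ and $\rho^\theta$ would have to come from $\mathrm{GG}_{i-1}$. This forces $i=d-1$, and then a constituent of $\Pi^{\langle d-1\rangle}$ would have a unitary central character. So some element $z$ of the Bernstein center of $H$ maps $\Pi^\infty$ into $\Pi_c$ and does not vanish at $\Pi^-\times\sigma_0$.

For $v\in\Pi_c$, the component $v(\sigma)$ in (\ref{planch}) is a regular function of the unramified twists of the factors of $\sigma_0$. For $v\in\Pi^\infty$ we have $v(\sigma)=(zv)(\sigma)/z(\sigma)$, which is continuous near $\sigma_0$. The map $v\mapsto v(\sigma_0)$ is an $H$-map onto $(\Pi^-\times\sigma_0)^\infty$. The same holds for $\Pi'$. Let $m$ and $m'$ be the constants that Lemma \ref{ggp} attaches to these two maps.

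For Arthur type representations, $\eps(\Pi_\phi\times\Pi_{\phi''}^\vee)=\prod_{a,b}\eps(\phi_a\otimes\phi_b''^\vee)^{ab}$. Writing $\langle X\rangle=\eps((\pi-\pi')\otimes X^\vee)$, we obtain
\begin{equation}\label{mm}
m/m'=\langle\sigma_0\rangle^j\prod_b\langle\phi_b\rangle^{j(b-1)+b(j-1)}=\langle\sigma_0\rangle^j\prod_b\langle\phi_b\rangle^{j+b}.
\end{equation}

We have $AT=\kappa T'A\Gamma$. Hence for $v\in\Pi^\infty$, $v'\in\Pi'^\infty$ and almost all $\sigma$, there is an equality of inner products
\begin{equation}\label{ae}
\big(A(\sigma^\theta)(Tv)(\sigma^\theta),\,(T'v')(\sigma^\theta)\big)=\kappa\,\big(A(\sigma)(\Gamma v)(\sigma),\,v'(\sigma)\big).
\end{equation}

Let $j=1$. We can take $A(\sigma)$ to be the identity. The operator $\Gamma$ is a continuous scalar function of $\sigma$, with value $\langle\sigma_0\rangle$ at $\sigma_0$ because the $L$-factors cancel there. So (\ref{ae}) holds at $\sigma_0$, and it gives $m/m'=\kappa\langle\sigma_0\rangle$. With (\ref{mm}) and (\ref{nu}) this proves the theorem for $j=1$.

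Let $j\ge2$. In the compact model, $A(\sigma)$ does not depend on the unramified twists. By stability, there is a Bernstein component of $G_{N-j}$ that occurs in $\Pi^-\times\sigma_0$ and on which $\Gamma=1$. Applying its projector, we find $v$ with $\Gamma v=v$ and $v(\sigma_0)\ne0$. Both sides of (\ref{ae}) are now continuous. At $\sigma_0$ we get $\kappa=\kappa_0\,m/m'$, where $\kappa_0$ is the constant for $j-1$ and $\Pi_0^-\times\sigma_0$. By induction and (\ref{nu}),
\[
\kappa_0=\langle\sigma_0\rangle^j\prod_b\langle\phi_b\rangle^{(j+b)(\min(j,b)-1)} .
\]
The product of this with (\ref{mm}) is the right side of (\ref{nu}).
\end{proof}

\section{Local character expansions}

\subsection{Related parameters}

Fix a test datum of type $\lambda$ and an integer $j\le N$. Let $\Xi$ and $V$ be $j$-dimensional spaces of linear forms and of vectors, in perfect duality. They determine a conjugate $H_{\Xi,V}$ of $G_{N-j}$, and the compression $f_{\Xi,V}$ of $f$ to $\Xi^\perp$ along $V$. In dual bases of $\Xi$ and $V$,
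\[
\det(x-f_{\Xi,V})=\det(x-f)\,\det\big(\Xi(x-f)^{-1}V\big).
\]
The matrix $\bigwedge^j(x-f)^{-1}$ has a pole of order $\lambda_1+\dots+\lambda_j$ at $x=0$. So on a dense open set of pairs, the eigenvalue $0$ of $f_{\Xi,V}$ has multiplicity exactly $N-\lambda_1-\dots-\lambda_j$. We call such pairs \emph{good}.

\begin{lemma}\label{deep}
Let $\Sigma$ be a finite set of inertial classes of supercuspidal representations, and let $(\Xi,V)$ vary in a compact set of good pairs. Let $\tau$ be an irreducible representation of $H_{\Xi,V}$ that contains $\chi_l|_{K_l\cap H_{\Xi,V}}$. If $l$ is large, independently of $\tau$, then the part of the cuspidal support of $\tau$ lying in $\Sigma$ has total dimension at most $N-\lambda_1-\dots-\lambda_j$.
\end{lemma}

\begin{proof}
Conjugate $H_{\Xi,V}$ to $G_{N-j}$ by an element of a compact set. The compression becomes a bounded matrix $X$, and $\tau$ contains the character of $K'=1+\varpi^{2l+C}M_{N-j}(\fo)$ given by $t_lX$. The representation $\tau$ is a subquotient of $\tau_1\times\tau_2$, where $\tau_2$ is the product of the supercuspidals in $\Sigma$. Let $m$ be its dimension. There is a congruence subgroup $K''$ of $G_m$, depending only on $\Sigma$ and $m$, whose fixed vectors generate $\tau_2$ \cite{BD}.

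Apply Mackey's formula to the normal subgroup $K'$ of $GL_{N-j}(\fo)$. After an integral conjugation, $X$ is block triangular up to an error $O(t_l^{-1}\varpi^{-2l})$, and $\tau_2$ contains the character given by $t_lX_2$, where $X_2$ is the second diagonal block. This character is trivial on the intersection of $K'$ with some conjugate $gK''g^{-1}$. By duality,
\[
t_lX_2\in\varpi^{-2l-C'}M_m(\fo)+g\,\varpi^{-C'}M_m(\fo)\,g^{-1}
\]
for a constant $C'$. So the characteristic polynomial of $X_2$ tends to $x^m$ as $l\to\infty$. The non-zero eigenvalues of $X$ stay away from $0$, and the bound follows.
\end{proof}

\begin{lemma}\label{close}
Let $\phi,\phi'$ be as in Theorem \ref{sign}. Let $k\ge0$ satisfy $k\ge\sum_{i\le j}(\lambda(\phi)_i-\lambda_i)$. Suppose that either $k=0$, or $s$ is an involution and
\[
|\gamma((\pi-\pi')\otimes\sigma^\vee)-1|\le\tfrac1{10}\quad\text{for all tempered $\sigma$ with $\dim\sigma\le k$.}
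\]
Then $\nu(\phi)\tr(s\,|\,\CE_l(\Pi))=\nu(\phi')\tr(s\,|\,\CE_l(\Pi'))$ for large $l$.
\end{lemma}

\begin{proof}
Put $\epsilon=0$ if $k=0$, and $\epsilon=1/10$ otherwise. Translating Theorem \ref{compare} gives $B_V=\kappa A_\Xi\Gamma_{\Xi,V}$ for every pair in duality. Also $sA_\Xi s^{-1}=B_{s\Xi}$, where $\Xi\mapsto s\Xi$ is a homeomorphism from spaces of forms to spaces of vectors.

Choose $\Xi,\Xi',V$ such that $(\Xi,V)$, $(\Xi',V)$ and $(\Xi',s\Xi)$ are good. For large $l$, the pairs $(g\Xi,V)$ with $g\in K_l$ also stay in a compact set of good pairs. Let $\Sigma$ contain the cuspidal support of $\Pi$, and the supports of the finitely many circles of dimension at most $N$ on which $\gamma((\pi-\pi')\otimes\delta^\vee)$ is not identically $1$.

Let $v\in\CE_l(\Pi)$ be a unit vector. For each of our pairs, $v$ has components only in those $\Pi^{[j]}\times\sigma$ that contain $\chi_l$. The factor $\Pi^{[j]}$ has support in $\Sigma$ and dimension $N-\sum_{i\le j}\lambda(\phi)_i$. By Lemma \ref{deep}, the part of $\sigma$ with support in $\Sigma$ has dimension at most $k$. Hence each of the operators $\Gamma$ moves $v$ by at most $\epsilon$. Chaining the pairs, we obtain
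\[
\|gA_\Xi v-\chi_l(g)A_\Xi v\|\le2\epsilon\quad(g\in K_l),\qquad\|sA_\Xi v-\kappa A_\Xi sv\|\le3\epsilon .
\]

If $\epsilon=0$, then $A_\Xi$ embeds $\CE_l(\Pi)$ in $\CE_l(\Pi')$ and carries $\kappa s$ to $s$. Otherwise take $v$ with $sv=\zeta v$, $\zeta=\pm1$. The distance from $A_\Xi v$ to the $\kappa\zeta$-eigenspace of $s$ in $\CE_l(\Pi')$ is at most $5\epsilon<1$. So orthogonal projection embeds one eigenspace in the other. In both cases, exchanging $\pi$ and $\pi'$ shows that the dimensions agree. Theorem \ref{sign} finishes the proof.
\end{proof}

We can now prove the converse theorem for germs.

\begin{theorem}\label{related}
Let $\phi,\phi'\in\CP$ be supported in $a\le r$. If $\phi_a$ and $\phi'_a$ are $k$-related for all $a$, then
\[
\ord\big(\nu(\phi)\Theta[\phi]-\nu(\phi')\Theta[\phi']\big)>\alpha h(\phi)+(k-r)/4 .
\]
\end{theorem}

\begin{proof}
We may assume that $\phi$ and $\phi'$ differ at a single place $j$. By (\ref{nu}) and (\ref{hyp}), adding the same hyperbolic terms to both does not affect the statement. So we may assume that they are effective and that $\pi=\phi_j$ and $\pi'=\phi'_j$ are non-zero. Put $\Delta=\pi-\pi'$.

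Suppose the inequality in Lemma \ref{close} holds. Then by Lemma \ref{test}(1), the difference contains only orbits with $k_j>k$, and Lemma \ref{degree} gives the theorem. We reduce to this case in two steps. Each step changes $\Delta$ by some $\Delta_1+\Delta_1^\theta$ with $\Delta_1$ balanced. By (\ref{dual}) and (\ref{nu}), this does not change $\nu(\phi')/\nu(\phi)$.

By hypothesis, $\eps(\Delta\otimes\delta^\vee)$ is constant on each circle of dimension at most $k$. It equals $1$ on the $\theta$-stable circles and on almost all others. For each exceptional $\delta\in\CD_1$, take $\Delta_1=\beta_{\delta|\cdot|^z}-\beta_\delta$ with $z$ imaginary. By (\ref{beta}), a suitable $z$ makes the constant equal to $1$ on the circles of $\delta$ and $\delta^\theta$. We can write $\Delta_1=\tau-\tau'$, where $\tau$ and $\tau'$ are effective and have the same summands up to unramified twists. Add $\tau+\tau^\theta$ to $\pi$ and $\tau'+\tau'^\theta$ to $\pi'$. This multiplies both germs by $Z(u(\tau,j))=Z(u(\tau',j))$. So we may assume that $\eps(\Delta\otimes\sigma^\vee)=1$ whenever $\dim\sigma\le k$.

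Now let $M=2m+1$. Replace $\pi$ by $\sum_\zeta\pi\otimes\zeta$, where $\zeta$ runs over the unramified characters with $\zeta^M=1$, and do the same for $\pi'$. The $\eps$-factors remain $1$. Each Euler factor $1-xq^{-1/2}$, where $|x|\le1$, becomes $1-x^Mq^{-M/2}$. The number of these factors is bounded independently of $M$ and $\sigma$. So the inequality in Lemma \ref{close} holds for all large $m$.

This replacement multiplies the two germs by $Z(u(\pi,j))^m$ and $Z(u(\pi',j))^m$. The quotient $U=Z(u(\pi',j))/Z(u(\pi,j))$ preserves $\ord$. We conclude that
\[
\nu(\phi)\Theta[\phi]\equiv U^m\nu(\phi')\Theta[\phi']
\]
for all large $m$, modulo terms of order greater than $\alpha h(\phi)+(k-r)/4$. Comparing $m$ with $m+1$ gives $U\Theta[\phi']\equiv\Theta[\phi']$. The theorem follows.
\end{proof}

\subsection{The product formula}

For $a\ge1$ and $\delta\in\CD_0\cup\CD_1$ put
\[
y_{a,\delta}=\delta^\natural[a-1]-2\delta^\natural[a]+\delta^\natural[a+1]\in\CP .
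\]
Then $h(y_{a,\delta})=\dim\delta^\natural$.

\begin{lemma}\label{move}
Let $y=y_{a,\delta}$ and $\beta=\beta^\natural_\delta[a]$. For every $\phi\in\CP$,
\[
\nu(\phi+\beta)\,\Theta[\phi+\beta]=\nu(\phi)\,\big(\Theta[\phi]-\Theta[\phi+y]\big).
\]
\end{lemma}

\begin{proof}
Put $u=u(\delta,a)$. Tadi\'c's identity in the Grothendieck group \cite{Ta,Ba} is
\[
u|\cdot|^{1/2}\times u|\cdot|^{-1/2}=u(\delta,a-1)\times u(\delta,a+1)+u(\delta^-,a)\times u(\delta^+,a).
\]
If $\delta\in\CD_1$, then $\nu(\phi+\beta)=\nu(\phi)$. The lemma follows by applying $Z$ and (\ref{hyp}).

Let $\delta\in\CD_0$. We may assume that $\phi-2\delta[a]$ is effective, with representation $\Pi_0$. Consider $X_z=u|\cdot|^z\times\Pi_0\times u|\cdot|^{-z}$. Its twisted germ does not depend on $z$, and neither does its restriction to $GL_N(\fo)\rtimes\langle\theta\rangle$. By Lemma \ref{whit}, $X_0=\Pi_\phi$ with the Whittaker normalization. The constituents of $X_{1/2}$ are $\Pi_{\phi+y}$ and $\Pi_{\phi+\beta}$. By Lemma \ref{whit} again, the first has the Whittaker normalization. On the second, $\theta$ acts by a sign $c$ times that normalization. Thus
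\[
\Theta[\phi]=\Theta[\phi+y]+c\,\Theta[\phi+\beta].
\]

Take a datum (II) of type $\lambda(\phi)=\lambda(\phi+\beta)$, which is greater than $\lambda(\phi+y)$. By Lemma \ref{test}(2), $\CE_l(\Pi_{\phi+y})=0$, while $\CE_l(\Pi_\phi)$ and $\CE_l(\Pi_{\phi+\beta})$ are lines. So $c$ is the ratio of the eigenvalues of $s$ on these lines. By Lemma \ref{close} with $k=0$, this ratio is $\nu(\phi+\beta)/\nu(\phi)$.
\end{proof}

Fix a set $\Omega\ni1$ of representatives for the $\theta$-stable characters of $E^\times$ modulo those of the form $\chi\chi^\theta$. If $E=F$, it consists of the characters of order at most $2$. Otherwise it has two elements. A \emph{label} $\iota$ is a sequence of pairs $(w_a,\omega_a)\in\Z\times\Omega$, almost all equal to $(0,1)$. We put
\[
R_\iota=\Theta\Big[\sum_a\big(\omega_a+(w_a-1)\cdot1\big)[a]\Big].
\]
By (\ref{hyp}), $R_\iota$ is a monomial in the $e_a^{\pm1}$ times the twisted germ of a product of characters $\omega_a\circ\det$ and $1_a$.

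Given $\phi\in\CP$, write $w_a=\dim\phi_a$ and $\det\phi_a=\omega_a\chi_a\chi_a^\theta$, with $\omega_a\in\Omega$ and $\chi_a$ unitary. Take $\chi_a=1$ if $\phi_a=0$. Put
\[
\phi_a^\circ=\omega_a+\chi_a+\chi_a^\theta+(w_a-3)\cdot1 .
\]
Then $\Theta[\phi^\circ]=R_\iota$ for $\iota=(w_a,\omega_a)$, and $\phi_a-\phi_a^\circ$ is balanced. Let $(n_{a,\delta})$ be a system of exponents (\ref{expo}) for $\phi_a-\phi^\circ_a$, chosen to be zero if $\phi_a=0$. We extend $\Theta$ linearly to the group ring of $\CP$, and write $y_{a,\delta}$ for the basis element $[y_{a,\delta}]$.

\begin{theorem}\label{main}
For every $\phi\in\CP$ we have in $\hat\CG$
\[
\Theta[\phi]=\frac{\nu(\phi^\circ)}{\nu(\phi)}\;\Theta\Big([\phi^\circ]\prod_{a\ge1}\ \prod_{\delta\in\CD_0\cup\CD_1}\Phi_{a,\delta}\Big).
\]
Here $\nu(\phi^\circ)/\nu(\phi)=\pm1$, and with $y=y_{a,\delta}$ and $n=n_{a,\delta}$,
\[
\Phi_{a,\delta}=\begin{cases}(1-y)^{\lceil n/2\rceil}(1+y)^{\lfloor n/2\rfloor}&\text{if }\delta\in\CD_0,\\(1-y)^n&\text{if }\delta\in\CD_1.\end{cases}
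\]
The product is expanded as a power series in the $y_{a,\delta}$.
\end{theorem}

\begin{proof}
Let $\phi$ be supported in $a\le r$. The series has finitely many terms with a given value of $h$, and all terms are supported in $a\le r+1$. So it converges by (\ref{order}). The same applies to the series below.

Write $\beta=\beta_\delta^\natural[a]$, and define an invertible operator on the group ring by
\[
C_{a,\delta}[\phi']=\frac{\nu(\phi'+\beta)}{\nu(\phi')}\,[\phi'+\beta].
\]
Lemma \ref{move} says that $\Theta\circ C_{a,\delta}=\Theta\circ(1-y_{a,\delta})$. By (\ref{nu}), the sign in $C_{a,\delta}$ is a character of $\phi'\in\CP$. Its value on $y_{b,\delta'}$ is $\eps(\beta^\natural_\delta\otimes\delta'^{\natural\vee})$ raised to the power
\[
(a+b+1)\big(\min(a,b-1)+\min(a,b+1)\big),
\]
which is odd exactly when $a=b$. By (\ref{beta}), $C_{a,\delta}$ therefore anticommutes with $y_{a,\delta}$ if $\delta\in\CD_0$. In all other cases it commutes with $y_{b,\delta'}$.

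Put $\Phi_n(y)=(1-y)^{\lceil n/2\rceil}(1+y)^{\lfloor n/2\rfloor}$, so that $\Phi_{n+1}(y)=(1-y)\Phi_n(-y)$. For $\delta\in\CD_0$ we get
\[
\Theta\circ\Phi_n(y)\,C=\Theta\circ C\,\Phi_n(-y)=\Theta\circ\Phi_{n+1}(y).
\]
Hence $\Theta\circ C^n=\Theta\circ\Phi_n(y)$ for all $n\in\Z$. For $\delta\in\CD_1$ we get $\Theta\circ C^n=\Theta\circ(1-y)^n$ in the same way.

Let $\phi^{(k)}=\phi^\circ+\sum_a\sum_{\dim\delta\le k}n_{a,\delta}\,\beta_\delta^\natural[a]$. Applying the product of the $C_{a,\delta}^{n_{a,\delta}}$ to $[\phi^\circ]$ gives
\[
\nu(\phi^{(k)})\,\Theta[\phi^{(k)}]=\nu(\phi^\circ)\,\Theta\Big([\phi^\circ]\prod_a\prod_{\dim\delta\le k}\Phi_{a,\delta}\Big).
\]
By (\ref{approx}) and Theorem \ref{related}, the left side tends to $\nu(\phi)\Theta[\phi]$ as $k\to\infty$.
\end{proof}

The theorem writes $\Theta[\phi]$ as $\pm R_\iota$ plus an integral combination of germs $\Theta[\phi']$ with $h(\phi')>h(\phi)$. Apply it again to each $\phi'$, and continue. Every step increases $h$ by at least $1$ and $r$ by at most $1$. So only finitely many terms have $h=h(\phi)+i$, and by (\ref{order}) they have order at least $\alpha h(\phi)+(i-r)/4$. We obtain a convergent expansion
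\begin{equation}\label{final}
\Theta[\phi]=\sum_\iota m(\phi,\iota)\,R_\iota,\qquad m(\phi,\iota)\in\Z .
\end{equation}
Each $m(\phi,\iota)$ is computed from finitely many conductors and root numbers. Any choices of the $\chi_a$ and of the exponents may be used.

If $\Pi_\phi$ is a representation of $G_N$, then $\Theta[\phi]$ has no component of degree greater than $N^2/2$. It therefore suffices to keep the components of (\ref{final}) of degree at most $N^2/2$. These involve a finite set $I_N$ of labels, which does not depend on $\phi$.

\begin{remark}
Take $\phi=S_3[1]$, the Steinberg representation of $G_3$. Then $S_3-3\cdot1=2\beta_1+\beta_{S_2}$, and the theorem gives
\[
e_1\Theta[\phi]=(e_1^2-e_2)\,\Theta[1[1]]-\Theta[1[1]+S_2[2]].
\]
In the second application the sign is $\eps(\beta_1)=-1$, and
\[
\Theta[1[1]+S_2[2]]=-e_2\,\Theta[1[1]]+e_1\,\Theta[1[3]].
\]
Thus $\Theta[\phi]=e_1\Theta[1[1]]-\Theta[1[3]]$. This is the familiar difference between a principal series and the trivial representation.
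\end{remark}

\begin{remark}
For tempered $\phi$, the terms with $h=1$ add up to $-\sum_\chi\Theta[\phi^\circ+y_{1,\chi}]$. The sum is over the finitely many $\theta$-stable characters $\chi$ with $\eps(\phi_1\otimes\chi^{-1})\ne\eps(\phi_1^\circ\otimes\chi^{-1})$. For unitary groups the degree of an orbit is exactly $\sum(i-1)\lambda_i$, so the subregular coefficients depend on $\phi$ through a signed count of such characters. This may be compared with the point counts on hyperelliptic curves in \cite{Ts2}.
\end{remark}

\subsection{Classical groups}

Let $G$ be a quasi-split symplectic, special orthogonal or unitary group over $F$. For $SO_{2n}$, characters are averaged over $O_{2n}$. An Arthur parameter of $G$ gives an effective $\phi\in\CP$ through the standard representation, or through standard base change.

We quote two results of Arthur \cite[Theorem 2.2.1]{Ar} and Mok \cite[Theorem 3.2.1]{Mok}. First, the stable character $S\Theta_\phi$ of the packet transfers to the twisted character of $\Pi_\phi$. Second, if $\pi$ is tempered with parameter $\phi$ and component group $\mathcal S_\phi$, then
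\begin{equation}\label{endo}
\Theta_\pi=\frac1{|\mathcal S_\phi|}\sum_{x\in\mathcal S_\phi}\langle x,\pi\rangle\,\mathrm{Trans}_{G_x}^G\big(S\Theta_{\phi_x^+}\otimes S\Theta_{\phi^-_x}\big).
\end{equation}
Here the endoscopic group $G_x$ is a product of two groups of the same kinds. The parameters $\phi_x^\pm$ are the eigenspaces of an involution representing $x$, twisted by characters that depend only on the endoscopic datum.

\begin{corollary}\label{classical}
There are finitely many constants $c_\CO(\iota)$ and $c_{\CO,G_x}(\iota^+,\iota^-)$, independent of $\phi$ and $\pi$, with the following properties. For every Arthur parameter $\phi$ of $G$ and every nilpotent orbit $\CO$,
\[
c_\CO(S\Theta_\phi)=\sum_{\iota\in I_N}m(\phi,\iota)\,c_\CO(\iota).
\]
For every tempered representation $\pi$ of $G(F)$, with parameter $\phi$,
\[
c_\CO(\pi)=\frac1{|\mathcal S_\phi|}\sum_{x\in\mathcal S_\phi}\langle x,\pi\rangle\sum_{\iota^+,\iota^-}m(\phi_x^+,\iota^+)\,m(\phi_x^-,\iota^-)\,c_{\CO,G_x}(\iota^+,\iota^-).
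\]
\end{corollary}

\begin{proof}
Every sufficiently regular $g\in G(F)$ near $1$ is a norm of some $\exp(Y)s$, with $s$ an involution and $Y$ small. The stable class of a norm is unique, up to $O_{2n}$ in the even orthogonal case. So the transfer identity expresses $S\Theta_\phi(g)$ as $\Theta[\phi](s,Y)$ times a factor that does not depend on $\phi$.

The $\hat\mu_\CO$ are linearly independent near $0$ \cite{HC}. Hence $c_\CO(S\Theta_\phi)$ is a linear function of $\Theta[\phi]$. Extend it to a linear function on $\hat\CG$ that vanishes on elements of order greater than $N^2/2$, and let $c_\CO(\iota)$ be its value on $R_\iota$. Then (\ref{final}) gives the first formula. Near $1$, an endoscopic transfer depends only on the germ at $1$ of the stable character, and it does so linearly. So (\ref{endo}) gives the second formula.
\end{proof}

\appendix
\section{Assumptions}

The residue characteristic is arbitrary everywhere, and $E/F$ may be wildly ramified. We use $\mathrm{char}(F)=0$ for the exponential map and for the results quoted from \cite{HC,Cl,MW,LM}.

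Theorems \ref{related} and \ref{main} concern only $GL_N$ and are unconditional. The endoscopic classification \cite{Ar,Mok} is used only in Corollary \ref{classical}. That corollary inherits the hypotheses of those works, in particular the twisted weighted fundamental lemma.

\begin{thebibliography}{99}
\bibitem{Ar} J. Arthur, \emph{The endoscopic classification of representations}, AMS Colloq. Publ. 61, 2013.
\bibitem{AC} H. Atobe and D. Ciubotaru, Endoscopic transfer and the wavefront upper bound conjecture, arXiv:2602.22504.
\bibitem{Ba} A. I. Badulescu, On $p$-adic Speh representations, Bull. Soc. Math. France 142 (2014).
\bibitem{Be} J. Bernstein, $P$-invariant distributions on $GL(N)$ and the classification of unitary representations of $GL(N)$, Lecture Notes in Math. 1041, 1984.
\bibitem{BD} J. Bernstein (written by P. Deligne), Le ``centre'' de Bernstein, in \emph{Repr\'esentations des groupes r\'eductifs sur un corps local}, Hermann, 1984.
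\bibitem{BZ} J. Bernstein and A. Zelevinsky, Induced representations of reductive $p$-adic groups I, Ann. Sci. ENS 10 (1977).
\bibitem{BP} R. Beuzart-Plessis, Plancherel formula for $GL_n(F)\backslash GL_n(E)$ and applications to the Ichino--Ikeda and formal degree conjectures for unitary groups, Invent. Math. 225 (2021).
\bibitem{Ch} K. Y. Chan, Ext-multiplicity theorem for standard representations of $(GL_{n+1},GL_n)$, Math. Z. 303 (2023).
\bibitem{CK} D. Ciubotaru and J.-L. Kim, The ($\Gamma$-asymptotic) wavefront sets: $GL_n$, arXiv:2408.07581.
\bibitem{Cl} L. Clozel, Characters of non-connected, reductive $p$-adic groups, Canad. J. Math. 39 (1987).
\bibitem{DH} P. Deligne and G. Henniart, Sur la variation, par torsion, des constantes locales d'\'equations fonctionnelles de fonctions $L$, Invent. Math. 64 (1981).
\bibitem{GK} I. Gelfand and D. Kazhdan, Representations of the group $GL(n,K)$ where $K$ is a local field, in \emph{Lie groups and their representations}, 1975.
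\bibitem{Go} D. Gottlieb, A certain class of incidence matrices, Proc. Amer. Math. Soc. 17 (1966).
\bibitem{Gu} M. Gurevich, On local character expansions for principal series representations of general linear groups, arXiv:2405.16872.
\bibitem{HC} Harish-Chandra, \emph{Admissible invariant distributions on reductive $p$-adic groups}, Univ. Lecture Ser. 16, AMS, 1999.
\bibitem{HL} G. Henniart and B. Lemaire, \emph{Repr\'esentations des espaces tordus sur un groupe r\'eductif connexe $p$-adique}, Ast\'erisque 386, 2017.
\bibitem{HII} K. Hiraga, A. Ichino and T. Ikeda, Formal degrees and adjoint $\gamma$-factors, J. Amer. Math. Soc. 21 (2008).
\bibitem{Ho} R. Howe, The Fourier transform and germs of characters, Math. Ann. 208 (1974).
\bibitem{JPSS} H. Jacquet, I. Piatetski-Shapiro and J. Shalika, Rankin--Selberg convolutions, Amer. J. Math. 105 (1983).
\bibitem{JLZ} D. Jiang, D. Liu and L. Zhang, Arithmetic wavefront sets and generic $L$-packets, preprint, 2022.
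\bibitem{KT} O. Kivinen and C.-C. Tsai, Shalika germs for tamely ramified elements in $GL_n$, preprint, 2022.
\bibitem{Ko} T. Konno, Twisted endoscopy and the generic packet conjecture, Israel J. Math. 129 (2002).
\bibitem{KNT} A. Kuniba, T. Nakanishi and Z. Tsuboi, The canonical solutions of the $Q$-systems and the Kirillov--Reshetikhin conjecture, Comm. Math. Phys. 227 (2002).
\bibitem{LM} E. Lapid and Z. Mao, Local Rankin--Selberg integrals for Speh representations, Compos. Math. 156 (2020).
\bibitem{MW} C. M\oe glin and J.-L. Waldspurger, Mod\`eles de Whittaker d\'eg\'en\'er\'es pour des groupes $p$-adiques, Math. Z. 196 (1987).
\bibitem{Mok} C. P. Mok, Endoscopic classification of representations of quasi-split unitary groups, Mem. Amer. Math. Soc. 235 (2015).
\bibitem{Sp} L. Spice, Explicit asymptotic expansions for tame supercuspidal characters, Compos. Math. 154 (2018).
\bibitem{Ta} M. Tadi\'c, On characters of irreducible unitary representations of general linear groups, Abh. Math. Sem. Univ. Hamburg 65 (1995).
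\bibitem{Ts} C.-C. Tsai, Computations of orbital integrals and Shalika germs, arXiv preprint.
\bibitem{Ts2} C.-C. Tsai, A formula for certain Shalika germs of ramified unitary groups, Compos. Math. 153 (2017).
\bibitem{Wa} J.-L. Waldspurger, Calcul d'une valeur d'un facteur $\varepsilon$ par une formule int\'egrale, Ast\'erisque 347 (2012).
\end{thebibliography}
\end{document}
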